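# The Square-Root Law of Demand: A Dichotomy for Exchange Economies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which families of preferences make exchange economies tractable. The criterion is one inequality on individual demand: the law of demand, written in the square roots of prices. If every trader satisfies it, then for arbitrary endowments the equilibria form a convex set in these coordinates, a trading-post process is nonexpansive, and approximate equilibria are computable in polynomial time. If one utility function violates it, markets built from that function and single-minded traders can have disconnected equilibria and are PPAD-hard. No smoothness is assumed. This answers the dichotomy question of Chen, Paparas and Yannakakis. It also raises the classical bound on relative risk aversion that guarantees a unique, globally stable equilibrium from 1 to the optimal value 2.

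## 1. Introduction

Brânzei, Devanur and Rabani [BDR] seek an efficient decentralized process that brings an exchange economy to equilibrium. They prove that lazy proportional response converges for linear utilities, and ask more broadly which dynamics lead to efficient exchange. We address the underlying question: for which preferences can an efficient process exist at all?

### Previous results

**Dynamics.** Under gross substitutes, tâtonnement converges [ABH], and a discrete version runs in polynomial time [CMV]. Cheung, Cole and Tao [CCT] extend lazy proportional response to gross substitutes with normal goods.

**Algorithms.** CES markets have a convex formulation for exponents $\rho>0$, and a different one for $-1\le\rho<0$ [CMPV]. The latter also yields uniqueness, and its power substitution in prices is a precursor of our coordinates. Certain separable and nested CES families are treated in [CV, JV].

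**Uniqueness.** For additively separable utilities and arbitrary endowments, the standard sufficient condition is relative risk aversion at most 1. The Mitiushin–Polterovich bound of 4 requires collinear endowments. For two goods and $I$ types with a common HARA utility, Loi and Matta obtain the bound $I/(I-1)$. See [TW, LM].

**Hardness.** Chen, Paparas and Yannakakis [CPY] prove PPAD-hardness for CES with any fixed $\rho<-1$, and for any "non-monotone" family combined with linear utilities. They ask whether some property of utility families separates polynomial time from hardness. They also ask whether the linear utilities can be removed. We answer both questions.

### The model

We use the framework of [CPY]. A *utility* is a continuous, quasi-concave, locally nonsatiated function $u:\mathbb R^k_+\to\mathbb R$. Let $D_u(p)$ be its set of optimal bundles at prices $p\gg0$ and income 1. This correspondence is upper hemicontinuous, has nonempty compact convex values, and satisfies $p\cdot x=1$.

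A trader *applies* $u$ if her utility is $u(x_{j_1}/b_1,\dots,x_{j_k}/b_k)$ for distinct goods $j_1,\dots,j_k$ and positive units $b_1,\dots,b_k$. In a *$\mathcal U$-market*, every trader applies a member of the family $\mathcal U$. As in [CPY], every family contains the *single-minded* utility $u(x)=x$.

There are $m$ goods, each in positive supply. Trader $i$ has a nonzero endowment $e_i\ge0$ and demand $X_i(p)$ at income $p\cdot e_i$. Excess demand is $Z(p)=\sum_i(X_i(p)-e_i)$. An *equilibrium* is a vector $p\gg0$ with $0\in Z(p)$. A market is *strongly connected* if the graph with an edge $k\to j$ whenever an owner of $k$ wants $j$ is strongly connected.

A bundle is *$\varepsilon$-optimal* for $i$ at $p$ if it lies in
$$\operatorname{conv}\bigcup\{X_i(p'):(1+\varepsilon)^{-1}p\le p'\le(1+\varepsilon)p\}.$$
Its cost is within a factor $(1+\varepsilon)^2$ of her income. It is at least as good as anything affordable with $(1+\varepsilon)^{-2}$ times her income. An *$\varepsilon$-equilibrium* is a vector $p\gg0$ admitting $\varepsilon$-optimal bundles with $\sum_i x_i\le(1+\varepsilon)\sum_i e_i$. The definition in [CPY] requires exactly optimal bundles, so hardness for our notion implies hardness for theirs.

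Computational inputs are rational. A *demand oracle* returns a point within a requested distance of $D_u(p)$.

Powers, logarithms, quotients and the product $\circ$ of vectors are coordinatewise, and $|\cdot|$ is the Euclidean norm.

### New results

**Definition.** A utility obeys the *square-root law* if, for all $x\in D_u(p)$ and $x'\in D_u(p')$,
$$\sum_j\sqrt{p_jp'_j}\,(x_j+x'_j)\ge2. \tag{SR}$$
Equivalently, $(\sqrt p-\sqrt{p'})\cdot(\sqrt p\circ x-\sqrt{p'}\circ x')\le0$. The law is unaffected by changing units or adding unwanted goods.

**Theorem 1 (dichotomy).** Let $\mathcal U$ be any family of utilities.

**(A)** Suppose every member obeys (SR). In every $\mathcal U$-market, the set $\{\sqrt p:p\text{ is an equilibrium}\}$ is convex. Given demand oracles, an $\varepsilon$-equilibrium is computable in time polynomial in the input size and $\log(1/\varepsilon)$.

**(B)** Suppose some $u\in\mathcal U$ violates (SR). Finding an $\varepsilon$-equilibrium is PPAD-hard for inverse-polynomial $\varepsilon$, even in strongly connected markets where each trader applies $u$ or is single-minded. Some such market has a disconnected equilibrium set. If $D_u$ is a $C^1$ function, some market using only $u$ has an equilibrium that is linearly unstable under the tâtonnement $\dot p=p\circ Z(p)$.

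**Proposition 2.** The following utilities obey (SR), and so can be mixed freely in (A).

- **(a)** Nested CES utilities with all elasticities of substitution in $[1/2,\infty]$. These include linear utilities, Cobb–Douglas utilities, and CES with $\rho\ge-1$.
- **(b)** Increasing transforms of $\sum_j\varphi_j(x_j)$, where each $\varphi_j$ is concave, strictly increasing and differentiable on $(0,\infty)$, and $x^2\varphi_j'(x)$ is nondecreasing. For smooth $\varphi_j$, this says that the relative risk aversion $-x\varphi_j''/\varphi_j'$ is at most 2.
- **(c)** Utilities with single-valued, gross-substitutes demand and normal goods.

A CES utility on at least two goods with elasticity below $1/2$ violates (SR).

For the dynamics, normalize supplies to 1. In the Shapley–Shubik trading post used in [BDR], trader $i$ bids $b_{ij}$ on good $j$. Its price is $p_j=\sum_i b_{ij}$, and she receives $b_{ij}/p_j$ units. Let each trader move her bids toward what she would like to spend at current prices:
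$$\dot b_i\in p\circ X_i(p)-b_i,\qquad p(0)\gg0,\quad \textstyle\sum_jp_j(0)=1. \tag{1}$$
Her total bid $B_i$ satisfies $\dot B_i=p\cdot e_i-B_i$, the continuous form of the lazy budget rule of [BDR]. Trade occurs at all times, and prices follow the tâtonnement $\dot p\in p\circ Z(p)$.

**Theorem 3 (dynamics).** Suppose every trader obeys (SR), and put $\delta=\sum_i\min_je_{ij}\ge0$.

- **(i)** Any two solutions of (1) satisfy
$$|\sqrt{p(t)}-\sqrt{p'(t)}|\le e^{-\delta t/2}\,|\sqrt{p(0)}-\sqrt{p'(0)}|.$$
- **(ii)** Let $(p^*,x^*)$ be an equilibrium with $\sum_jp_j^*=1$. Assume one of the following:
  - $\delta>0$.
  - Every utility has type (a), or type (b) with strictly concave $\varphi_j$, and the graph with edges $k\to j$ whenever $e_{ik}x^*_{ij}>0$ for some $i$ is strongly connected.

  Then $p^*$ is the unique equilibrium up to scaling, $p(t)\to p^*$, and every limit point of the allocations is an equilibrium allocation.
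- **(iii)** Suppose some trader has equal Cobb–Douglas weights and owns $\delta_0>0$ of every good. From uniform prices, iterate $b_i\leftarrow(1-\eta)b_i+\eta\,p\circ x_i$, with any $x_i\in X_i(p)$ and fixed $\eta\in(0,1)$. The normalized equilibrium $p^*$ exists, and
$$|\sqrt{p(t)}-\sqrt{p^*}|^2\le2(1-\eta\delta_0)^t+\eta m^2/\delta_0^3.$$

**Corollary 4.**

- **(i)** Suppose each trader has utility $\sum_{j=1}^m\varphi_{ij}(x_j)$, with $\varphi_{ij}'>0>\varphi_{ij}''$, $\varphi'_{ij}(0+)=\infty$, and relative risk aversion at most 2. For any numbers of traders and goods and any endowments, the equilibrium is unique and globally stable under (1).
- **(ii)** For CES markets with any mixture of exponents $\rho_i\in[-1,1)$, given in unary, an $\varepsilon$-equilibrium with exactly optimal bundles is computable in time polynomial in the input size and $\log(1/\varepsilon)$.

The constant 2 is optimal, because CES markets with any $\rho<-1$ can have several equilibria [G].

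## 2. Utilities of types (a) and (b)

We prove Proposition 2(a,b) here and the rest in Section 5. For type (a), and for strictly concave type (b), we also show that
$$\text{equality in (SR) implies }\sum_j\sqrt{p_jp'_j}\,x'_j=1. \tag{E}$$

**Type (a).** Let $c(p)$ be the cost of one unit of utility, and put $g(q)=\sqrt{c(q^2)}$. A nest of elasticity $\sigma$ combines its children's costs as $c=(\sum_k\alpha_kc_k^{1-\sigma})^{1/(1-\sigma)}$. Hence
$$g=\Big(\sum_k\alpha_kg_k^{2-2\sigma}\Big)^{1/(2-2\sigma)},$$
with a geometric mean for $\sigma=1$ and a minimum for $\sigma=\infty$. Power means of exponent at most 1 are concave and nondecreasing. By induction, $g$ is concave.

Let $x\in D_u(q^2)$. Then $u(x)=g(q)^{-2}$, so $(\sum_jx_jy_j^2)^{1/2}\ge g(y)/g(q)$ for all $y\gg0$, with equality at $y=q$. Comparing derivatives at $q$ in direction $q'-q$ and using concavity gives
$$\sum_jq_jq'_jx_j\ge g(q')/g(q).$$
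Add the symmetric inequality and use $t+1/t\ge2$. This proves (SR) and (E).

**Type (b).** Let $\lambda,\lambda'>0$ be the budget multipliers, so that $\varphi_j'(x_j)\le\lambda p_j$, with equality if $x_j>0$. Put $a_j=\sqrt{\lambda p_j}$ and $a'_j=\sqrt{\lambda'p'_j}$. We claim that
$$(a_j-a'_j)(a_jx_j-a'_jx'_j)\le0.$$
It suffices to consider $a_j>a_j'$ and $x_j>0$. Then $\varphi'_j(x_j)>\varphi'_j(x'_j)$, so $x'_j>x_j$. The claim follows because $x\sqrt{\varphi_j'(x)}$ is nondecreasing. Summing over $j$ gives
$$\sum_j\sqrt{p_jp'_j}(x_j+x'_j)\ge\frac{\lambda+\lambda'}{\sqrt{\lambda\lambda'}}\ge2.$$

Under equality, $\lambda=\lambda'$ and each summand in the claim vanishes. With strict concavity, $a_j=a'_j$ implies $x_j=x_j'$. Thus $\sqrt{p_j}\,x_j=\sqrt{p'_j}\,x'_j$ for every $j$, which gives (E). ∎

## 3. Monotonicity and dynamics

Put $q=\sqrt p$ and $F(q)=q\circ Z(q^2)$. Walras's law says that $f\cdot q=0$ for $f\in F(q)$.

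**Lemma 5.** Suppose every trader obeys (SR), and let $\delta=\sum_i\min_je_{ij}$. For $f\in F(q)$ and $f'\in F(q')$,
$$-(f-f')\cdot(q-q')=f\cdot q'+f'\cdot q\ge2\delta\big(|q||q'|-q\cdot q'\big)\ge0.$$

*Proof.* Let $w_i,w'_i$ be the two incomes of trader $i$. Apply (SR) at prices $p/w_i$ and $p'/w'_i$:
$$f\cdot q'+f'\cdot q=\sum_{i,j}q_jq'_j(x_{ij}+x'_{ij}-2e_{ij})\ge2\sum_i\Big(\sqrt{w_iw'_i}-\sum_je_{ij}q_jq'_j\Big). \tag{2}$$
Each bracket is nonnegative by Cauchy–Schwarz. As a function of $e_i$ it is concave and homogeneous of degree one, hence superadditive. It is therefore at least its value at $(\min_je_{ij})\mathbf 1$. ∎

In particular, $z_j+2p_j\,\partial z_j/\partial p_j\le0$ wherever the derivative exists. A family is non-monotone in the sense of [CPY] when some market has $z_j\ge0$ and $\partial z_j/\partial p_j>0$. Every such family therefore falls under Theorem 1(B).

**Convexity in Theorem 1(A).** Let $q$ be a convex combination of two zeros of $F$. By Lemma 5, $f\cdot q\ge0$ for all $y\gg0$ and $f\in F(y)$. Taking $y=q+ta$ with small $t>0$, Walras's law gives $f\cdot a\le0$. Let $t\downarrow0$. For every direction $a$, some $f\in F(q)$ then has $f\cdot a\le0$. Since $F(q)$ is compact and convex, it contains 0. ∎

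**Lemma 6.** A market has an equilibrium if some trader has equal Cobb–Douglas weights and owns a positive amount of every good.

*Proof.* Kakutani's theorem gives a point $p$ of $\Sigma_t=\{p:\sum_jp_j=1,\ p\ge t\mathbf 1\}$ and $z\in Z(p)$ such that $p$ maximizes $y\cdot z$ over $\Sigma_t$. Comparing with uniform $y$ gives $\sum_jz_j\le0$. As $z$ is bounded below, it is bounded independently of $t$. The Cobb–Douglas demand then bounds every $p_j$ below, independently of $t$. For small $t$, the point $p$ is relatively interior, so $z$ is a multiple of $\mathbf 1$. Walras's law gives $z=0$. ∎

**Proof of Theorem 3.** Solutions of (1) exist locally by the standard theorem for upper hemicontinuous inclusions with compact convex values. They exist for all time because $\sum_jp_j=1$ and $p(t)\ge e^{-t}p(0)$. Moreover, $|q|=1$ and $2\dot q\in F(q)$.

(i) Lemma 5 gives $\frac{d}{dt}|q-q'|^2\le-\delta|q-q'|^2$.

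(ii) We first show that
$$f\cdot q^*>0\quad\text{if }f\in F(q)\text{ and }q\text{ is not proportional to }q^*. \tag{3}$$
If $\delta>0$, this is Lemma 5. Otherwise, suppose $f\cdot q^*=0$ and put $r=q/q^*$. In (2), taken with $(q^*,x^*)$, both (SR) and Cauchy–Schwarz are tight for every trader. Together with (E), this gives
$$r_k=\sqrt{w_i/w_i^*}=\sum_j\frac{p_j^*x_{ij}^*}{w_i^*}\,r_j\qquad\text{whenever }e_{ik}>0.$$
The right side is a weighted average. Thus the set where $r$ is maximal is closed under outgoing edges, and $r$ is constant. This proves (3), and with it uniqueness.

Suppose $|q(t)-q^*|$ decreases to a positive limit. The midpoints $\bar q=(q(t)+q^*)/2$ then stay in a compact subset of the open orthant containing no multiple of $q^*$. By (3) and upper hemicontinuity, $\bar f\cdot q^*\ge c>0$ for all $\bar f\in F(\bar q)$. Applying Lemma 5 to $q$ and $\bar q$ gives
$$f\cdot q^*=f\cdot(q^*-q)\ge\bar f\cdot(q^*-q)=2\bar f\cdot q^*\ge2c.$$
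This is impossible, since $\frac d{dt}|q-q^*|^2=-f\cdot q^*$. Hence $p(t)\to p^*$.

Up to a vanishing term, $b_i(t)$ is an exponentially weighted average of earlier points of $p\circ X_i(p)$. So limit points of trader $i$'s allocation lie in the convex set $X_i(p^*)$. The allocations clear the market at all times.

(iii) Lemma 6 gives existence. The Cobb–Douglas trader ensures inductively that $p_j\ge\delta_0/m$, so $|z_j|\le m/\delta_0$. The update is $q_j\leftarrow q_j\sqrt{1+\eta z_j}$, and $\sqrt{1+y}\ge1+y/2-y^2/2$ for $y\ge-1$. Therefore $d=|q-q^*|^2=2-2q\cdot q^*$ satisfies
$$d(t+1)\le d(t)-\eta f\cdot q^*+\eta^2m^2/\delta_0^2\le(1-\eta\delta_0)d(t)+\eta^2m^2/\delta_0^2.$$
Iterating proves the bound. ∎

Corollary 4(i) follows. An equilibrium exists by the classical existence theorem, and every trader consumes every good, so Theorem 3(ii) applies.

## 4. The algorithm

We run the ellipsoid method and then combine its queries by linear programming, in the spirit of [PR].

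Normalize supplies to 1, assume $\varepsilon\le1/2$, and put $\delta=\varepsilon/4$. Add a trader with equal Cobb–Douglas weights and endowment $\delta\mathbf 1$. Below, $Z$ and $F$ refer to the enlarged market. Set
$$\ell=\frac{\delta}{4m},\quad M=\frac{8m^2}{\ell^2},\quad\gamma=\frac{\delta\ell}{M},\quad r=\frac{\delta\ell\gamma^2}{2M},\quad r'=\frac{r\gamma}{4M},\quad Q=[\ell,2]^m.$$

By Lemma 6, $F$ has a zero $q^*$ with $|q^*|=1$. The added trader's demand is $\delta/(mp_j^*)\le2$, so $q_j^*\ge p_j^*\ge2\ell$. Hence the ball $B(q^*,r)$ lies in $Q$. On $Q$, total income is at most $8m$, so $|f|\le M$ and $\|z\|_\infty\le M$.

Run the central-cut ellipsoid method on $Q$. At a center outside $Q$, cut with a violated facet. At a center $q_t\in Q$, use the oracles to find a nonzero rational $\tilde f_t$ within $r\gamma/(16m)$ of some $f_t=q_t\circ z_t\in F(q_t)$. Keep the halfspace $\tilde f_t\cdot(y-q_t)\ge0$. After polynomially many steps, with polynomial bit lengths, the surviving subset of $Q$ contains no ball of radius $r'$ [GLS, §3.2]. Note that $y\in Q$ survives the cut at $q_t$ whenever $f_t\cdot y\ge r\gamma/4$.

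Write $\hat q_t=q_t/|q_t|$, and call $t$ *near* if $|\hat q_t-q^*|\le\gamma$.

*Claim: some convex combination $\sum\lambda_tf_t$ over near queries has norm at most $\gamma$.*

Otherwise there is a unit vector $a$ with $f_t\cdot a\ge\gamma$ for all near $t$. (If there are no near queries, take any $a$.) Consider $y\in B(q^*+ra/2,\,r')\subset B(q^*,r)$.

- For near $t$, Lemma 5 gives $f_t\cdot q^*\ge0$, so $f_t\cdot y\ge r\gamma/2-Mr'=r\gamma/4$.
- For other $t$, it gives $f_t\cdot q^*\ge\delta|q_t|\gamma^2\ge2Mr$, so $f_t\cdot y\ge Mr$.

The whole ball survives. This contradiction proves the claim.

Take convex weights $\mu_t\propto\lambda_t|q_t|$. Then $|\sum\mu_t\hat q_t\circ z_t|\le\gamma/\ell$. Replacing $\hat q_t$ by $q^*$ gives
$$\Big\|\sum\mu_tz_t\Big\|_\infty\le\frac{\gamma/\ell+\gamma M}{2\ell}\le\delta.$$
The original market's excess demands satisfy $z_t^0\le z_t+\delta\mathbf 1$, so $\sum\mu_tz_t^0\le(\varepsilon/2)\mathbf 1$. Also, near queries have $|\hat q_{tj}/q_j^*-1|\le\delta/(2M)$. Their normalized prices $\hat q_t^2$ thus agree within a factor $1+\varepsilon$.

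Let $\tilde z_t^0$ approximate $z_t^0$ within $\varepsilon/4$. For each query $s$, use linear programming to seek convex weights with $\sum\mu_t\tilde z_t^0\le(3\varepsilon/4)\mathbf 1$, supported on queries whose normalized prices are within a factor $1+\varepsilon$ of $\hat q_s^2$. This succeeds for every near $s$. Any success certifies that $\hat q_s^2$ is an $\varepsilon$-equilibrium. This completes Theorem 1(A). ∎

For Corollary 4(ii), the closed form of CES demand provides the oracle. Changing prices by factors of at most $1+\varepsilon$ changes demand by a factor of at most $(1+\varepsilon)^{2\sigma+2}$, where $\sigma=1/(1-\rho)$. Running the algorithm with a polynomially smaller $\varepsilon$ therefore suffices.

## 5. Every violation produces an unstable market

### Smoothing

Let $S(y)=\{e^y\circ x:x\in D_u(e^y)\}$ be the spending shares at log-prices $y$. Changing units translates $y$. A *smoothing* of $u$ is a function
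$$s(y)=\int S(y+\beta)\,\phi(\beta)\,d\beta,$$
where $\phi$ is a smooth, compactly supported probability density.

**Lemma 7.**

- **(i)** $D_u$ is single-valued almost everywhere. Hence smoothings are well-defined smooth maps into the simplex.
- **(ii)** On any compact set, a smoothing is uniformly approximated by finite convex combinations $\sum_r\lambda_rS(y+\beta_r)$ with $\lambda_r$ and $e^{\beta_r}$ rational. The approximation is uniform over all selections from $S$.
- **(iii)** If $u$ violates (SR), there are a smoothing $s$ and an integer vector $a$ with distinct entries such that, for $H=Ds(0)$,
$$2a^\top Ha>\sum_js_j(0)a_j^2. \tag{4}$$

*Proof.* (i) Let $v$ be the indirect utility. If $x\in D_u(p)$ and $d\cdot x<0$, local nonsatiation gives $v(p+d)>v(p)$. Distinct bundles in $D_u(p)$ are not parallel. It thus suffices to fix $\theta>0$ and a compact cube of positive prices, and to show that the closed set $E$ of its points having two demands at angle at least $\theta$ is null.

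Suppose not. Draw $p$ uniformly from $E$ and $d$ uniformly from a small ball about 0. Then $v(p+d)>v(p)$ with probability at least $1/2+\theta/(2\pi)$. As the radius tends to zero, $p+d\in E$ with probability tending to 1. Conditioned on that event, $(p,p+d)$ is exchangeable, so the probability is at most $1/2+o(1)$. This is a contradiction.

(ii) Round $\beta$ to increasingly fine finite sets of points with rational exponentials, writing $[\beta]_n$ for the result. Let $y_n\to y$. By (i) and upper hemicontinuity, for almost every $\beta$ all selections from $S(y_n+[\beta]_n)$ converge to $S(y+\beta)$. By dominated convergence, the resulting mixtures converge to $s(y)$. Since $y_n\to y$ was arbitrary, convergence is uniform on compact sets. Finally, perturb the weights to be rational.

(iii) We first move the violation to points of single-valued demand. Given $x\in D_u(p)$, a vector $c$ and $\eta>0$, put $d=c-(c\cdot x+\eta)p$. Then $d\cdot x=-\eta$. By (i), choose prices $p_n=p+t_nd_n$ with unique demands $x_n$, where $t_n\downarrow0$ and $d_n\to d$.

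For large $n$, the bundle $x$ is strictly affordable at $p_n$. So $u(x_n)>u(x)$, and $p\cdot x_n>1=p_n\cdot x_n$. Thus $d_n\cdot x_n<0$, which gives
$$\limsup c\cdot x_n\le c\cdot x+\eta.$$
Apply this at both prices of a violating pair, with $c=\sqrt{p\circ p'}$ and small $\eta$. We obtain a violating pair at which demand is single-valued, and hence continuous.

A sufficiently concentrated smoothing $s$ also violates the law at this pair. That is, $G(q)=s(2\log q)/q$ has $(q-q')\cdot(G(q)-G(q'))>0$. By the mean value theorem, the quadratic form of $DG$ takes a positive value at some point. At a point $q$ and direction $q\circ a$, that form equals
$$2a^\top Ds(y)\,a-\sum_js_j(y)a_j^2,\qquad y=2\log q. \tag{5}$$
Translate $\phi$ so that $y=0$. Perturb $a$ to have distinct rational entries, and clear denominators. ∎

**The rest of Proposition 2.** For type (c), $S_j$ is nondecreasing in $y_l$ for $l\ne j$, and $e^{-t}S_j(y+t\mathbf 1)$ is nonincreasing in $t$. Smoothings inherit both properties. So $H$ has nonnegative off-diagonal entries and $H\mathbf 1\le s$. Shares sum to one, so $\mathbf 1^\top H=0$. Hence
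$$2a^\top Ha=\sum_j(H\mathbf 1)_ja_j^2-\sum_{j\ne l}H_{jl}(a_j-a_l)^2\le\sum_js_ja_j^2,$$
and Lemma 7(iii) gives (SR).

For CES, the unsmoothed shares satisfy $Ds=(1-\sigma)(\operatorname{diag}s-ss^\top)$. When $s\cdot a=0$, expression (5) equals $(1-2\sigma)\sum_js_ja_j^2$. This gives a violation when $\sigma<1/2$. ∎

### The ring

From now on, $u$ violates (SR), and $s,a,H$ are as in (4). We build a cyclic market, in the spirit of Scarf's examples [S].

The goods are $\mathbb Z_N$, with $N$ large. For each $g\in\mathbb Z_N$ and each sign $\pm$, a population owns one unit of good $g$. It spends the fraction
$$s_j\Big(\big(\log(p_{g\pm a_l}/p_g)\big)_l\Big)$$
of its income on good $g\pm a_j$. Let $V_g(p)$ be total spending on good $g$, minus $2p_g$.

The field $V$ is smooth, with $V(\mathbf 1)=0$, $\sum_gV_g=0$ and $V\ge-2p$. Its flow $\Phi_T$ therefore exists on the open orthant for all $T\ge0$ and preserves $\sum_gp_g$.

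**Lemma 8.** For large $N$, the matrix $J=DV(\mathbf 1)$ is symmetric and circulant, and has a positive eigenvalue.

*Proof.* Invariance under rotations and reflection gives the first two properties. Put $\theta=2\pi/N$. Differentiating $V$ shows that $(\cos\theta g)_g$ is an eigenvector with eigenvalue
$$\lambda=2\Big[\sum_js_j(0)\cos\theta a_j-1+\sum_{j,l}H_{jl}\big(\cos\theta(a_l-a_j)-\cos\theta a_j\big)\Big].$$
Expanding and using $\mathbf 1^\top H=0$ gives
$$\lambda=\theta^2\Big(2a^\top Ha-\sum_js_j(0)a_j^2\Big)+O(\theta^4),$$
which is positive for large $N$. ∎

If $D_u$ is $C^1$, the same argument applies with $s$ a translate of $S$. The ring is then a finite market using only $u$. This proves the instability assertion in Theorem 1(B).

## 6. From instability to PPAD-hardness

Chains of submarkets are used for amplification in [CPY]. Here we make the equilibrium equations of a layered market simulate the time evolution of the unstable ring. This gives logic gates without any further information about $u$.

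### 6.1 Gadgets

A *gadget* consists of layers of goods, numbered $0,\dots,n$. A *solution* is a sequence of positive price vectors satisfying
$$p^t=c^t+R^tp^{t-1}+v^t,\qquad v^t\in p^t\circ Z^t(p^t),\qquad 1\le t\le n. \tag{6}$$
The data are as follows.

- $c^t$ and $R^t$ are nonnegative and rational. The columns of $R^t$ sum to at most 1, and $c^t+R^t\mathbf 1\gg0$.
- $Z^t$ is the excess demand of a finite, possibly empty, set of *internal traders* with rational data. They apply $u$, and own and want only goods of layer $t$.

The *cost* of the gadget is the sum of all entries of all $c^t$. By Walras's law, the price sum of any layer is at most the price sum of layer 0 plus the cost.

A continuous map $f$ between open orthants is *realizable* if there is a constant $C$ with the following property. For every compact $K$ and $\eta>0$, some gadget of cost at most $C$ has $|p^n-f(p^0)|\le\eta$ in every solution with $p^0\in K$.

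**Lemma 9.** Affine maps $p\mapsto c+Rp$ of the above form are realizable. So is $\Phi_T$ for every positive integer $T$. Realizable maps are closed under composition, Cartesian products, and $f\mapsto\kappa f(\cdot/\kappa)$ for rational $\kappa>0$.

*Proof.* An affine map needs one layer. For composition, concatenate gadgets and use uniform continuity on a compact neighborhood of the intermediate image. For products, pad with identity layers and place the gadgets side by side. For scaling, multiply every $c^t$ by $\kappa$ and use homogeneity of $Z^t$.

For $\Phi_T$, take $n$ layers with $c^t=0$ and $R^t$ the identity, and put $\tau=T/n$. Replace $s$ in the ring by a finite mixture from Lemma 7(ii), obtaining a correspondence $\tilde V$. Represent its $r$th component by a trader with endowment $\tau\lambda_r$ and units $\tau\lambda_re^{\beta_r}$. Then (6) becomes
$$p^t\in p^{t-1}+\tau\tilde V(p^t).$$
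Every solution preserves the price sum and has $(1+2\tau)p^t\ge p^{t-1}$, so $p^t\ge e^{-2T}p^0$. All solutions and true trajectories starting in $K$ thus lie in a compact convex subset $K'$ of the open orthant, independent of $n$ and of the mixture.

Choose the mixture so that $\tilde V$ is within $\tau$ of $V$ on $K'$. The errors $E_t=|p^t-\Phi_{t\tau}(p^0)|$ satisfy $E_t\le E_{t-1}+O(\tau)E_t+O(\tau^2)$. Hence $E_n=O(\tau)$, uniformly on $K$. The cost is zero. ∎

### 6.2 Threshold gates

Each diagonal entry of $D\Phi_T(\mathbf 1)=e^{TJ}$ equals its trace divided by $N$. By Lemma 8, we can fix $T$ so that these entries exceed 2. The columns sum to 1, so each column also has a negative entry.

Consequently, two coordinates of $\Phi_T(P,1,\dots,1)$ give smooth realizable scalar maps $\psi_0,\psi_1$ with
$$\psi_0(1)=\psi_1(1)=1,\qquad\psi_0'(1)>2,\qquad\psi_1'(1)<0,\qquad0<\psi_i(P)<P+N-1.$$

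Put $A=(1+\psi_0)/2$. Then $A(1)=1$, $A'(1)>1$, and $1/2<A(P)<(P+N)/2$. So $A$ has nearest fixed points $P_-\in(1/2,1)$ and $P_+\in(1,N)$ on the two sides of 1. Write $\omega=P_+-P_-$.

Choose a small rational $\kappa\in(0,1)$ such that
$$L(P)=(1-\kappa)P+\kappa A(P)$$
is increasing on $[P_-,P_+]$. This map is realizable: split $P$ into $((1-\kappa)P,\kappa P)$, apply $\kappa A(\cdot/\kappa)$ to the second part, and add. Its iterates converge to $P_-$ uniformly on compact subsets of $[P_-,1)$, and to $P_+$ uniformly on compact subsets of $(1,P_+]$. Also, $L(P)\le\max(P,N)$ for all $P>0$.

Fix $\iota\in(0,1/2)$ such that $\psi_1$ is strictly decreasing on $[1-\iota,1+\iota]$, and both this interval and its image lie in $[P_-,P_+]$. Fix a positive rational $h\le\iota/(12N)$, and put $\Delta=h\omega/100$.

Let $\Theta_+$ be a sufficiently high iterate of $L$, and let $\Theta_-(P)=\Theta_+(\psi_1(P))$. These realizable maps satisfy:

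- **(G1)** $\Theta_\pm(P)\le P+N$ for all $P>0$.
- **(G2)** $\Theta_\pm(P)\in[P_-,P_+]$ if $|P-1|\le\iota$.
- **(G3)** If $\Delta\le|P-1|\le\iota$, then $\Theta_\pm(P)$ is within $\omega/20$ of $P_+$ when $\pm(P-1)>0$, and of $P_-$ otherwise.

Let $C$ be a cost bound for both maps. Fix gadgets realizing them within $\omega/40$ on $K=[1/4,C+3]$. These two gadgets are finite rational objects depending only on $u$.

**Lemma 10.** There is $\xi_0>0$ with the following property. Suppose either gadget has input $P\in K$, and its equations hold within $\xi_0$ using $\xi_0$-optimal internal bundles. Then its output is within $\omega/20$ of the corresponding value $\Theta_\pm(P)$.

*Proof.* Otherwise, take counterexamples with errors tending to zero. Summing (6) bounds the prices above. They are bounded away from zero by induction on layers, because
$$(1+\text{internal supply of }j)\,p_j^t\ge(c^t+R^tp^{t-1})_j-o(1).$$
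Pass to a subsequence along which prices and bundles converge. By upper hemicontinuity and convexity of demand, the limit is an exact solution. Its output error is at least $\omega/20$, a contradiction. ∎

### 6.3 The reduction

We reduce from Pure-Circuit, which is PPAD-complete [DFHM]. Each node is the output of exactly one gate, and must be assigned a value in $\{0,1,\bot\}$. There are two kinds of gate.

- A NOR gate outputs 1 if both inputs are 0, and outputs 0 if either input is 1.
- A PURIFY gate has one input and two outputs. At least one output must be a bit. If the input is a bit, both outputs must equal it.

By inserting trees of PURIFY gates, we may assume that each node feeds at most one gate. Let $\nu$ be the number of nodes.

**Wiring.** Give each node $v$ a gadget, with input price $P_v$ and output price $Y_v$, and a threshold $t_v$. A NOR output uses $\Theta_-$ and threshold $0.5$. The two outputs of a PURIFY gate use $\Theta_+$ and thresholds $0.3$ and $0.7$.

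Let $\mathrm{in}(v)$ be the inputs of the gate producing $v$. Impose
$$P_v=c_v+h\sum_{w\in\mathrm{in}(v)}Y_w, \tag{7}$$
where $c_v\in[1/2,1]$ is rational and within $\Delta$ of $1-h|\mathrm{in}(v)|P_--h\omega t_v$. With $\bar Y_w=(Y_w-P_-)/\omega$, equation (7) says, up to an error $\Delta$, that
$$P_v-1=h\omega\Big(\sum_{w\in\mathrm{in}(v)}\bar Y_w-t_v\Big). \tag{8}$$

**The market.** Take all gadget goods and internal traders, and one more good called money. Add these single-minded traders:

- For each constant term $c$ in the equation for good $j$, a trader owning $c$ units of money who wants $j$.
- For each linear term $\alpha p_k$ in that equation, a trader owning $\alpha$ units of $k$ who wants $j$.
- The preceding traders own at most one unit of each gadget good. Give the rest of that unit to a trader who wants money.

At money price 1, equations (6) and (7) are exactly the clearing conditions for the gadget goods.

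Finally, put $\varepsilon=1/(k_0\nu)$, where $k_0$ is a large constant integer. For each gadget good, add a trader with $\varepsilon$ units of it who wants money, and a trader with $\varepsilon$ units of money who wants it. Also add a trader who owns one unit of money and wants money.

The market is strongly connected and has polynomial size. Every good is wanted by a single-minded trader, so allowing zero prices would create no further solutions.

**Bounding the errors.** Take any $\varepsilon$-equilibrium and normalize the money price to 1. Let $W$ be the total value of all endowments, and $z$ the excess demand of the witnessing bundles. Constants in $O(\cdot)$ depend only on the two gadgets.

Each trader's spending differs from her income by at most $3\varepsilon$ times that income. Hence $p\cdot z\ge-3\varepsilon W$. The positive terms $p_jz_j$ sum to at most $\varepsilon W$, so $|p_jz_j|\le4\varepsilon W$ for every $j$. Accounting for the single-minded traders' spending errors and for the last added traders, equations (6) and (7) hold within
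$$\xi=9\varepsilon W.$$
The entries of each $v^t$ also sum to at most $\xi$.

Summing over layers shows that every price in gadget $v$ is at most $P_v+C+O(\xi)$. By (7), $P_v\le1+\frac12\max_wY_w+\xi$. Therefore
$$\max_vP_v\le C+2+O(\xi),\qquad W=O(\nu)(1+\xi).$$
It follows that $\xi\le O(1/k_0)(1+\xi)$. For a sufficiently large $k_0$, we get $\varepsilon\le\xi\le\min(\xi_0,\Delta)$ and $P_v\in K$ for all $v$. Lemma 10 now applies to every gadget.

By (G1),
$$\max_vY_v\le1+\Delta+\tfrac12\max_vY_v+N+\omega/20,$$
so $\max_vY_v\le5N$. Equation (8) holds within $2\Delta$, and gives $|P_v-1|\le12hN\le\iota$.

**Decoding.** By (G2), every $\bar Y_v$ lies in $[-0.05,1.05]$. Suppose $\sum_{w\in\mathrm{in}(v)}\bar Y_w$ differs from $t_v$ by at least $0.1$. Then $P_v-1$ has the sign of this difference and magnitude at least $8\Delta$. By (G3), $\bar Y_v$ is within $0.05$ of the bit prescribed by its threshold gate.

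Assign node $v$ the value 0 if $\bar Y_v\le0.1$, the value 1 if $\bar Y_v\ge0.9$, and $\bot$ otherwise.

At a NOR gate, two 0 inputs have sum at most $0.2$, while a 1 input forces a sum of at least $0.85$. At a PURIFY gate, a bit is copied to both outputs, and every input is at distance at least $0.1$ from one of the two thresholds. All gates are satisfied, which proves PPAD-hardness.

### 6.4 Disconnected equilibria

Use the same construction with one node that feeds itself, with gadget $\Theta_+$ and threshold $0.5$. By the decoding argument, no equilibrium has $\bar Y\in[0.2,0.4]$. We show that there are equilibria on both sides of this interval.

Fix $b\in\{0,1\}$. In the clearing equation for the input good, replace $Y$ by its projection onto the interval where $|\bar Y-b|\le0.1$. Write each gadget good's clearing equation as
$$p_j\in\frac{\text{spending on }j}{\text{supply of }j}.$$
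This is a fixed-point problem for an upper hemicontinuous correspondence with compact convex values.

Consider the set where $p_j\ge\varepsilon/(\text{supply of }j)$ and the supply of layer $t$ has value at most $\Lambda_t$. Spending on each good is at least $\varepsilon$. Spending on layer 0 is bounded because of the projection. Spending on layer $t\ge1$ is at most $O(1)+\Lambda_{t-1}+\vartheta\Lambda_t$, where $\vartheta<1$ bounds the fraction of any good owned by internal traders. For sufficiently fast-growing $\Lambda_t$, the set is mapped into itself. Kakutani's theorem gives a fixed point.

Summing over layers bounds its prices independently of $k_0$, so the gadget equations hold within $O(\varepsilon)$. For large $k_0$, the projected form of (8), Lemma 10 and (G3) give $|\bar Y-b|\le0.05$. The projection is therefore inactive, and money clears by Walras's law.

There are thus equilibria with $\bar Y$ near 0 and near 1, and none with $\bar Y\in[0.2,0.4]$. The equilibrium set is disconnected. This completes the proof of Theorem 1. ∎

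## 7. Scope

The general algorithm uses demand oracles and approximately optimal bundles. The hardness result holds for that same notion, at inverse-polynomial accuracy. Theorem 3 concerns the bid adjustment (1) and its discrete version. Whether a damped form of proportional response itself converges under (SR) is not settled here.
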